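\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{df}[thm]{Definition}
\newtheorem{lema}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[J\'onsson subspaces of $\ell_\infty$]{Operator ranges, quasicomplements and J\'onsson subspaces of $\ell_\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46B26, 46B20, 47A05, 03E50.}
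\keywords{Banach space, separable quotient, operator range, quasicomplemented subspace, J\'onsson space, continuum hypothesis.}

\begin{document}

\begin{abstract}
A non-separable Banach space is called a J\'onsson space if all its closed subspaces of infinite codimension are separable. We prove that, under the continuum hypothesis, $\ell_\infty$ contains a J\'onsson space $E$. Every operator range in $E$ is separable or finite-codimensional, no closed subspace of $E$ of infinite dimension and codimension is quasicomplemented, and no non-separable closed subspace of $E$ has a separable quotient. This strengthens the recent counterexample to the separable quotient problem, and answers the question of Argyros whether a counterexample can be found inside $\ell_\infty$. Moreover, $E$ has a weakly compactly generated dual but no uncountable biorthogonal system, and each operator on $E$ has separable range or is Fredholm of index zero. The existence of J\'onsson spaces turns out to be independent of ZFC.
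\end{abstract}

\maketitle

\section{Introduction}

By a classical theorem of Murray and Mackey \cite{Mur,Mac}, every closed subspace $X$ of a separable Banach space $E$ has a \textbf{quasicomplement}, that is, a closed subspace $Y$ with $X\cap Y=\{0\}$ and $X+Y$ dense in $E$. Lindenstrauss \cite{L} showed that a non-separable space may contain subspaces without quasicomplements. What remains of the separable theory depends largely on whether $E$ has a separable (infinite-dimensional) quotient. According to Rosenthal \cite{R}, this happens exactly when $E$ has a quasicomplemented separable subspace of infinite dimension. According to Saxon and Wilansky \cite{SW}, it happens exactly when $E$ contains a proper dense \textbf{operator range} (the image of an operator from some Banach space into $E$).

Jim\'enez-Sevilla, Lajara and Ruiz-Risue\~no \cite{JLR} have shown that the mere existence of a separable quotient yields a rich supply of quasicomplements and of subspaces avoiding a given operator range. Under this assumption they extend theorems of Johnson \cite{Jo} and Plichko \cite{P}, and they obtain stronger conclusions when $E^*$ is weak$^*$-separable, as it is for subspaces of $\ell_\infty$. Their work leads to two questions. Is the assumption automatic for subspaces of $\ell_\infty$? And when it fails, must there be any non-trivial quasicomplemented subspace at all, or even a large subspace of infinite codimension?

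For arbitrary Banach spaces, the separable quotient problem has just been shown to be undecidable (relative to a measurable cardinal).

\begin{thm}[OpenAI {\cite[Theorem 1.1]{O}}]\label{th:O}
If the continuum is real-valued measurable, then every infinite-dimensional Banach space has a separable quotient. Under the continuum hypothesis \textup{(CH)}, there is an infinite-dimensional Banach space without separable quotients.
\end{thm}

In his account of this result, Argyros asks whether the counterexample is indecomposable, and whether under CH some non-separable closed subspace of $\ell_\infty$ has no separable quotient \cite[Questions 1 and 2]{A}. The purpose of this paper is to prove the following theorem.

\begin{thm}\label{th:intro}
Assume \textup{CH}. There exists a non-separable closed subspace $E\subset\ell_\infty$, with weakly compactly generated dual, in which every operator range is either separable or of finite codimension. Moreover, if $H$ is a non-separable closed subspace or an infinite-dimensional quotient of $E$, then:
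\begin{enumerate}
\item[(a)] $H$ has no separable quotient, and
\item[(b)] no closed subspace of $H$ of infinite dimension and codimension is quasicomplemented in $H$. In particular, $H$ is indecomposable.
\end{enumerate}
\end{thm}

Thus $E$ has only the two kinds of closed subspaces which every Banach space must have. The theorem gives a negative answer to both questions arising from \cite{JLR} and an affirmative one to the second question of Argyros. It also provides an indecomposable counterexample, although we do not decide whether the particular space of \cite{O} is indecomposable. That space has no infinite-dimensional quotient which embeds into $\ell_\infty$ (Remark \ref{rem:O}), so a new construction is needed.

The work has three further sections. In the next one we consider J\'onsson spaces and give a criterion for producing them (Theorem \ref{th:crit}). This is the only place where CH is used. In Section 3 we construct a family of auxiliary spaces and obtain a J\'onsson space (Theorem \ref{th:main}). No result of \cite{O} is assumed there, so we also get a proof of the second half of Theorem \ref{th:O}. In the last section we combine two auxiliary spaces to obtain a J\'onsson subspace of $\ell_\infty$ (Theorem \ref{th:linf}), and deduce that separable quotients cannot be dispensed with in the results of \cite{JLR} mentioned above (Corollary \ref{cr:JP}).

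Several ideas are borrowed. The strategy of perturbing the predual of a non-separable Gowers tree space is that of \cite{O}, and we use the perturbation argument in the form given in \cite[Section 2]{A}. The recursion which selects our perturbation is a linear analogue of the classical constructions of $S$-spaces under CH \cite{JKR}. The auxiliary norms rely on the methods of Schlumprecht \cite{S}, Argyros and Deliyanni \cite{AD}, Gowers and Maurey \cite{GM} and Gowers \cite{G}, with a coding on $\omega_1$ of the type introduced by Argyros, L\'opez-Abad and Todorcevic \cite{ALT}. Special functionals are added up as in Hagler's tree space \cite{H}. This gives upper $c_0$-estimates where \cite{O} has upper $\ell_r$-estimates, and it allows us to link every subspace of the dual to almost every coordinate.

All spaces are real, operators are bounded and linear, and a ``\textbf{separable quotient}'' is always infinite-dimensional. The closed unit ball of $E$ is $B_E$, and $A^\perp$ is the annihilator of $A$. We shall use Kato's theorem \cite[Proposition 2.c.4]{LT}: a strictly singular operator on an infinite-dimensional Banach space is compact, and of arbitrarily small norm, on a suitable infinite-dimensional closed subspace.

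\section{J\'onsson spaces}

The following terminology is modelled on that of group theory \cite{Sh80}.

\begin{df}
A non-separable Banach space is a J\'onsson space if each of its closed subspaces of infinite codimension is separable.
\end{df}

\begin{prop}\label{pr:basic}
Let $E$ be a J\'onsson space. Then:
\begin{enumerate}
\item[(1)] The non-separable closed subspaces and the infinite-dimensional quotients of $E$ are J\'onsson spaces. In particular, none of them has a separable quotient.
\item[(2)] Every operator range in $E$ is separable, or closed and finite-codimensional.
\item[(3)] No closed subspace of $E$ of infinite dimension and codimension is quasicomplemented.
\end{enumerate}
\end{prop}

\begin{proof}
The assertion on subspaces in (1) is obvious. If $\dim(E/X)=\infty$ then $X$ is separable, so $E/X$ is not. A closed infinite-codimensional subspace of $E/X$ is the image of one of $E$, hence it is separable.

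Let $R$ be a non-separable operator range. Then $\overline R$ is finite-codimensional and has no separable quotient. By the theorem of Saxon and Wilansky, $R=\overline R$. This proves (2).

Finally, let $X$ have infinite dimension and codimension. Any closed subspace $Y$ with $X\cap Y=\{0\}$ is infinite-codimensional. Hence $X+Y$ is separable and cannot be dense.
\end{proof}

Next we show how to obtain a J\'onsson space by a small change of predual.

\begin{thm}\label{th:crit}
Assume \textup{CH}. Let $E_0$ be a non-separable Banach space whose dual has density $\omega_1$, and let $Q:E_0^{**}\to W=E_0^{**}/E_0$ be the quotient map. Suppose that there are a bounded family $\{e_\alpha\}_{\alpha<\omega_1}\subset E_0^*$ and a family $\{\varphi_\gamma\}_{\gamma\in\Gamma}\subset E_0^{**}$ such that:
\begin{enumerate}
\item[(i)] $\{x(e_\alpha)\}_\alpha\in c_0(\omega_1)$ for each $x\in E_0^{**}$, and for each $\beta<\omega_1$ the subspace $E_{0,\beta}=\bigcap_{\alpha\ge\beta}\ker e_\alpha$ of $E_0$ is separable.
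\item[(ii)] There is $C>0$ with $\|\sum_\gamma a_\gamma Q\varphi_\gamma\|\le C\max_\gamma|a_\gamma|$ for all finite sums.
\item[(iii)] For each separable infinite-dimensional closed subspace $Z\subset E_0^*$ and each countable set $\Gamma_0\subset\Gamma$, there are $\gamma\in\Gamma$ and a weak$^*$-null sequence $\{z_n\}_n\subset Z$ such that $\varphi_\gamma(z_n)\to1$ and $\varphi_{\gamma'}(z_n)\to0$ for all $\gamma'\in\Gamma_0$.
\end{enumerate}
Then for every $\delta>0$ there is a J\'onsson space $E\subset E_0^{**}$ such that $E^*$ is isomorphic to $E_0^*$ and $\dist(x,E_0)\le\delta\|x\|$ for all $x\in E$.
\end{thm}

\begin{proof}
We may assume that $\delta\le1/10$. We identify $W^*$ with $E_0^\perp\subset E_0^{***}$. By (ii),
\begin{equation}\label{eq:l1}
\sum_{\gamma}|v(\varphi_\gamma)|\le C\|v\|,\qquad v\in W^*.
\end{equation}

\textsc{Step 1}: A biorthogonal system.

By CH we can list the separable infinite-dimensional closed subspaces of $E_0^*$ as $\{Z_\alpha\}_{\alpha<\omega_1}$. Well-order the pairs $i=(\alpha,\beta)$ with $\alpha\le\beta<\omega_1$ in type $\omega_1$. We choose $\gamma_i\in\Gamma$ and $v_i\in W^*$ by recursion. At stage $i=(\alpha,\beta)$, let $\Gamma_0$ consist of those $\gamma$ for which some earlier $v_{i'}$ does not vanish at $\varphi_\gamma$. This set is countable by \eqref{eq:l1}. Apply (iii) to $Z_\alpha$ and $\Gamma_0$ to get $\gamma_i$ and $\{z_n\}_n$, and let $v_i$ be a weak$^*$ cluster point of $\{z_n\}_n$ in $E_0^{***}$. The set $\Gamma_0$ contains all the earlier $\gamma_{i'}$ and does not contain $\gamma_i$. Therefore
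\begin{equation}\label{eq:bio}
v_{(\alpha,\beta)}\in Z_\alpha^{\perp\perp}\cap W^*\quad\text{and}\quad v_i(\varphi_{\gamma_{i'}})=\delta_{i,i'}\quad\text{for all } i,i'.
\end{equation}

\textsc{Step 2}: The new predual.

For each $\beta$ pick numbers $c_{(\alpha,\beta)}\in(0,1]$ which form a $c_0$-family on the countable set $\{\alpha:\alpha\le\beta\}$. By (i) and (ii), the formula
$$Bx=\eta\sum_{i=(\alpha,\beta)}c_i\,x(e_\beta)\,Q\varphi_{\gamma_i}$$
defines an operator $B:E_0^{**}\to W$. We fix $\eta>0$ so that $\|B\|\le\delta$. For $v\in W^*$ we have $B^*v=\eta\sum_i c_iv(\varphi_{\gamma_i})e_\beta$, and this series converges absolutely by \eqref{eq:l1}. Hence $B^*(W^*)\subset E_0^*$. Set
$$E=\ker(Q-B).$$
For $x\in E$ we have $\dist(x,E_0)=\|Bx\|\le\delta\|x\|$.

The rest of this step follows \cite{O,A}. Given $u_0\in E_0$, choose successively $u_{n+1}\in E_0^{**}$ with $Qu_{n+1}=Bu_n$ and $\|u_{n+1}\|\le\|u_n\|/5$. Then $x=\sum_{n\ge0}u_n$ belongs to $E$ and $\|x-u_0\|\le\|u_0\|/4$. By Riesz's lemma the unit sphere of $E_0$ contains an uncountable $3/4$-separated set, so $E$ is non-separable. The same inequality shows that the restriction map $E_0^*\to E^*$ is bounded below. This map is onto. Indeed, a functional on $E$ extends to an element $z+v$ of $E_0^{***}=E_0^*\oplus W^*$, and $z+v$ agrees on $E$ with $z+B^*v\in E_0^*$.

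\textsc{Step 3}: $E$ is a J\'onsson space.

Let $X\subset E$ be closed and infinite-codimensional. By Step 2, the elements of $X$ vanish on some $Z_\alpha$. If $x\in X$, $\beta\ge\alpha$ and $i=(\alpha,\beta)$, then \eqref{eq:bio} gives
$$0=v_i(Qx)=v_i(Bx)=\eta\,c_i\,x(e_\beta).$$
So $X$ annihilates $e_\beta$ for all $\beta\ge\alpha$, and therefore $Q(X)=B(X)$ is separable. By lifting a countable dense subset of the unit ball of $\overline{Q(X)}$ to a bounded set, we find a separable closed subspace $S\subset E_0^{**}$ with $Q(X)\subset Q(S)$. By (i) there is $\beta_0\ge\alpha$ such that $S$ annihilates $e_\beta$ for all $\beta\ge\beta_0$. Hence $X\subset S+E_{0,\beta_0}$, which is separable.
\end{proof}

\section{The main result}

In this section we show that the hypotheses of Theorem \ref{th:crit} can be met.

\begin{thm}\label{th:main}
Under \textup{CH}, there exists a J\'onsson space with weakly compactly generated dual.
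\end{thm}

The auxiliary space is defined in ZFC, in the generality required for Section 4. We start with a known form of Todorcevic's $\varrho$-function \cite{T}, and include the short proof.

\begin{lema}\label{lm:rho}
There are sets $C_k(\alpha)\subset[0,\alpha]$, for $\alpha<\omega_1$ and $k\ge1$, such that:
\begin{enumerate}
\item[(a)] $\alpha\in C_k(\alpha)\subset C_{k+1}(\alpha)$, $\ \bigcup_kC_k(\alpha)=[0,\alpha]$ and $|C_k(\alpha)|\le k$,
\item[(b)] $C_k(\gamma)=C_k(\alpha)\cap[0,\gamma]$ whenever $\gamma\in C_k(\alpha)$.
\end{enumerate}
\end{lema}

\begin{proof}
We use recursion on $\alpha$, requiring also that $k-|C_k(\alpha)|\to\infty$. Put $C_k(0)=\{0\}$. For $\alpha>0$ take a non-decreasing sequence $\{\alpha_n\}_n$ cofinal in $[0,\alpha)$. Choose $k_1<k_2<\cdots$ so that $\alpha_n\in C_{k_{n+1}}(\alpha_{n+1})$ and $|C_k(\alpha_n)|\le k-n$ for $k\ge k_n$. Put $C_k(\alpha)=\{\alpha\}$ for $k<k_1$, and $C_k(\alpha)=C_k(\alpha_n)\cup\{\alpha\}$ for $k_n\le k<k_{n+1}$. All the requirements follow from the corresponding ones for the $\alpha_n$.
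\end{proof}

A set is \textbf{$k$-small} if it is contained in some $C_k(\alpha)$. A $k$-small set is $(k+1)$-small, and each finite set is $k$-small for some $k$. By (b), the map $\pi_k(\alpha)=|C_k(\alpha)|$ is strictly increasing on every $k$-small set.

A \textbf{label} is a triple $(p,H,q)$, where $p,q\in\N$ and $H:\N\times\N\to\Q$ is finitely supported. We enumerate the tree of finite sequences of labels as $0,1,2,\ldots$, each sequence coming after its proper initial parts, and identify each \textbf{node} of the tree with its number. The label of a node $j\ge1$ is its last term. A \textbf{branch} is the set of finite initial parts of a finite or infinite sequence of labels. A node is also regarded as the finite branch which it determines.

For $\tau\ge0$, classify the branches according to their intersection with $[0,\tau]$. This gives a partition $\cP_\tau$ into at most $\tau+1$ \textbf{cells}. We write $U_\tau(b)$ for the cell containing $b$. The partitions become finer as $\tau$ grows, and every decreasing sequence of cells $U_\tau\in\cP_\tau$ has exactly one common branch.

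\begin{lema}\label{lm:cells}
Let $\mu\ge0$ be a function on cells. Suppose that, for all $\tau$, we have $\sum_{U\in\cP_\tau}\mu(U)\le1$ and
$$\mu(U)=\max\{\mu(V):V\in\cP_{\tau+1},\ V\subset U\},\qquad U\in\cP_\tau.$$
Then for each $\varepsilon>0$ there is a finite set $\cB\ne\emptyset$ of branches such that
$$\sum\{\mu(U):U\in\cP_\tau,\ U\cap\cB=\emptyset\}\le\varepsilon\quad\text{for all }\tau.$$
\end{lema}

\begin{proof}
Put $c(b)=\lim_\tau\mu(U_\tau(b))$. Any finite set of branches is separated by some $\cP_\tau$, so $\sum_bc(b)\le1$. Each cell $U$ contains a branch $b$ with $c(b)=\mu(U)$, obtained by passing repeatedly to a subcell with the same value. Thus it suffices to choose $\cB$ with $\sum_{b\notin\cB}c(b)\le\varepsilon$.
\end{proof}

We now define the spaces. Put
$$m_j=2^{j+1},\qquad n_0=2,\qquad n_j=m_j\,n_{j-1}^{\,j+2}\qquad(j\ge1).$$
Then $\sum_{j\ge1}1/m_j=1/2$ and $n_j/m_j^2\to\infty$.

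Let $\Lambda\subset\omega_1\times\N$ be an infinite set whose \textbf{levels} $\Lambda\cap(\{\alpha\}\times\N)$ are finite. For a function $y$ on $\Lambda$, let $\lev y$ be the set of those $\alpha$ such that $y$ is not identically zero on level $\alpha$. Let $\ran y$ be the least interval containing $\lev y$. For an interval $I\subset\omega_1$, the function $Iy$ equals $y$ on the levels in $I$ and zero elsewhere. We write $y<y'$ if all of $\lev y$ lies below all of $\lev y'$. A \textbf{block sequence} is a sequence $y_1<y_2<\cdots$ of non-zero finitely supported functions, and its linear span is a \textbf{block subspace}. If $\lev f$ is $p$-small, then $\pi_pf$ denotes the function on $\N\times\N$ obtained by moving each level $\alpha\in\lev f$ to $\pi_p(\alpha)$.

A \textbf{ground set} is a symmetric set $G$ of finitely supported functions $\Lambda\to\Q\cap[-1,1]$ which contains the coordinate functionals and is stable under the maps $g\mapsto Ig$. To any set $K$ of finitely supported rational functions on $\Lambda$ we attach the following objects.
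\begin{itemize}
\item For $j\ge1$, the set $K_j$ of all $m_j^{-1}(g_1+\cdots+g_d)$ with $d\le n_j$ and $g_1<\cdots<g_d$ in $K$.
\item A \textbf{special sequence} is a finite or infinite sequence $\{(f_n,j_n)\}_n$ such that $0,j_1,j_2,\ldots$ are the consecutive nodes of a branch, $0\ne f_n\in K_{j_n}$, $f_1<f_2<\cdots$, and the label $(p,H,q)$ of each $j_{n+1}$ $(n\ge1)$ satisfies
$$p\ge n,\qquad\lev(f_1+\cdots+f_n)\text{ is $p$-small},\qquad H=\pi_p(f_1+\cdots+f_n).$$
There is no condition on $q$, which we call the \textbf{free entry}.
\item A \textbf{$\tau$-segment with end $j$} is a function $I\sum_{j_n>\tau}f_n$, where $I$ is an interval and $\{(f_n,j_n)\}_n$ is a finite special sequence whose last node is $j$.
\item An \textbf{admissible sum} is a sum $\sum_r\pm s_r$ where, for some $\tau$, the $s_r$ are $\tau$-segments whose ends lie in different cells of $\cP_\tau$.
\end{itemize}
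If $t\ge\tau$, every $t$-segment is a $\tau$-segment with the same end. Branches in different cells of $\cP_\tau$ share no node greater than $\tau$, so each node is used at most once in an admissible sum.

From now on, $K$ is the smallest set which contains $G$, its own sets $K_j$ and its own admissible sums. By induction, $K$ is symmetric, is stable under $f\mapsto If$, and takes values in $[-1,1]$. Every $f\in K\setminus G$ belongs to some $K_j$ or is an admissible sum. In both cases it is a finite sum
\begin{equation}\label{eq:dec}
f=\sum_{h\ge1}g_h,\qquad g_h\in K_h,\qquad\|g_h\|_\infty\le1/m_h.
\end{equation}
Let $Y=Y(\Lambda,G)$ be the completion of $c_{00}(\Lambda)$ under $\|y\|=\sup_{f\in K}f(y)$. Put $\|y\|_G=\sup_{g\in G}g(y)$, and let $Y_0\subset Y^*$ be the closed span of the coordinate functionals. The maps $y\mapsto Iy$ are contractions, and we write $P_\lambda$ for the one given by $I=[0,\lambda)$. Since $K_j\subset K$,
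\begin{equation}\label{eq:low}
\sum_{l=1}^d\|I_ly\|\le m_j\|y\|\quad\text{for disjoint intervals }I_1,\ldots,I_d\text{ with }d\le n_j.
\end{equation}

\begin{lema}\label{lm:dual}
The canonical map $Y\to Y_0^*$ is an onto isometry.
\end{lema}

\begin{proof}
It is an isometry because $K\subset Y_0$. By \eqref{eq:low}, a sum of at most $n_j$ successive elements of $B_{Y_0}$ has norm at most $m_j$. So \eqref{eq:low} holds also for every $u\in Y_0^*$. We check that $P_\lambda u\in Y$ by induction on $\lambda\le\omega_1$. Successor steps are trivial. If $\lambda$ is a limit, then $\{P_\alpha u\}_{\alpha<\lambda}$ is a Cauchy net by \eqref{eq:low}, since $n_j/m_j\to\infty$. Its limit is $P_\lambda u$.
\end{proof}

The next lemma contains all that we need to know about the coding.

\begin{lema}\label{lm:rigid}
For each infinite branch $b$ there is a function $\psi_b$ on $\Lambda$ with the following property. Given a finite set $A\subset\omega_1$ and $t\in\N$, there is $t'$ such that, whenever a finite special sequence $\{(f_n,j_n)\}_n$ has its last node in $U_{t'}(b)$ and $\alpha\in A\cap\lev f_n$ for some $n$ with $j_n\le t$, the sum of the sequence equals $\psi_b$ on all levels $\le\alpha$.

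Moreover, at most one infinite special sequence has $b$ as its branch.
\end{lema}

\begin{proof}
Say that a special sequence with nodes in $b$ and of length greater than $n$ realizes the pair $(\alpha,n)$ if $\alpha\in\lev f_n$. In this case let $h_{\alpha,n}$ be the restriction of its sum to the levels $\le\alpha$. If $(p,H,q)$ is the label of $j_{n+1}$, then $\lev h_{\alpha,n}\subset C_p(\alpha)$ by Lemma \ref{lm:rho}(b), and $h_{\alpha,n}(\gamma,l)=H(\pi_p(\gamma),l)$ for $\gamma\in C_p(\alpha)$. So $h_{\alpha,n}$ does not depend on the sequence.

Call a pair stable if it is realized by arbitrarily long sequences. Let $(\alpha,n)$ and $(\alpha',n')$ be stable, with $\alpha\le\alpha'$. Choose $d>n,n'$ so that $D=\lev h_{\alpha,n}\cup\lev h_{\alpha',n'}$ is $d$-small, and let $(p,H,q)$ be the label of $j_{d+1}$. Both pairs are realized by sequences of length $d+1$. Hence $\pi_ph_{\alpha,n}$ and $\pi_ph_{\alpha',n'}$ are the restrictions of $H$ to the levels $\le\pi_p(\alpha)$ and $\le\pi_p(\alpha')$, respectively. As $p\ge d$, the map $\pi_p$ is strictly increasing on $D$. It follows that $h_{\alpha,n}$ is the restriction of $h_{\alpha',n'}$ to the levels $\le\alpha$. So there is a function $\psi_b$ which, for every stable pair $(\alpha,n)$, equals $h_{\alpha,n}$ on the levels $\le\alpha$.

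Given $A$ and $t$, take $d>t$ such that no unstable pair in $A\times[1,t]$ is realized by a sequence of length $d$. Since $n\le j_n$, the node $t'=j_d$ of $b$ has the required property.

Finally, an infinite special sequence with branch $b$ realizes only stable pairs. Hence $f_1+\cdots+f_n$ is the restriction of $\psi_b$ to its first few non-zero levels, and the number of these levels can be read from the label of $j_{n+1}$.
\end{proof}

Let $\Gamma(Y)$ be the set of branches of infinite special sequences. For $b\in\Gamma(Y)$ put $\varphi_b=\sum_nf_n$ and $\varphi_b^\tau=\sum_{j_n>\tau}f_n$. These are pointwise limits of segments, so they belong to $B_{Y^*}$. Clearly $\varphi_b-\varphi_b^\tau\in Y_0$. Since $K$ contains the admissible sums,
\begin{equation}\label{eq:c0}
\Big\|\sum_ra_r\varphi_{b_r}^\tau\Big\|\le\max_r|a_r|\quad\text{if the $b_r$ lie in different cells of }\cP_\tau.
\end{equation}

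A seminorm $q$ is \textbf{negligible} on a block subspace $V$ if $q(y_r)\to0$ for every bounded block sequence $\{y_r\}_r\subset V$. We call $G$ \textbf{singular} if every block subspace contains another one on which $\|\cdot\|_G$ is negligible.

\begin{rem}\label{rem:neg}\normalfont
A seminorm $q$ is negligible on the span of any normalized block sequence with $q(y_r)\le2^{-r}$. Such a sequence exists in $V$ provided that there is a constant $C$ with this property: for all $N$, each normalized block sequence in $V$ has terms $x_1<\cdots<x_N$ with $q(\sum_i(-1)^ix_i)\le C\sqrt N$. Indeed, for $N=n_j$ this sum has norm at least $n_j/m_j$ by \eqref{eq:low}.
\end{rem}

\begin{lema}\label{lm:count}
Let $j\ge1$, and let $\nu$ be a function on the subintervals $A$ of $\{1,\ldots,n_j\}$ such that $0\le\nu(A)\le|A|$ and
\begin{equation}\label{eq:rec}
\nu(A)\le13\,n_{j-1}+\frac{6|A|}{m_j}+\sum_{1\le h<j}\frac1{m_h}\max\sum_{l=1}^{n_h}\nu(A_l),
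\end{equation}
where the maxima are taken over disjoint (possibly empty) subintervals $A_l\subset A$. Then $\nu(\{1,\ldots,n_j\})\le26\,n_j/m_j$.
\end{lema}

\begin{proof}
Since $\sum_h1/m_h\le1/2$ and $n_{j-1}\ge2$, induction on $L\ge0$ gives
$$\nu(A)\le13\,n_{j-1}^{L+1}+(12/m_j+2^{-L})|A|.$$
Now take $L=j+1$.
\end{proof}

The following lemma is the main estimate.

\begin{lema}\label{lm:exact}
Let $G$ be singular. For each block subspace $V$ and each $j\ge1$ there are $u\in V$ and $f\in K_j$ such that $\|u\|\le78$, $f(u)=1$ and $\ran f\subset\ran u$.
\end{lema}

\begin{proof}
We may assume that $\|\cdot\|_G$ is negligible on $V$. Put $N=n_j$.

\textsc{Step 1}: Long averages.

For each $M$, every block subspace contains a vector $y=M^{-1}(w_1+\cdots+w_M)$ with $w_1<\cdots<w_M$, $\|w_l\|\le1$ and $\|y\|\ge1/2$. Otherwise, by iteration, the average of $M^{k+2}$ successive unit vectors would have norm at most $2^{-k-2}$. For large $k$ we have $M^{k+2}\le n_k$, and then this contradicts \eqref{eq:low}.

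For such a vector $y$ and $d\le M$ disjoint intervals, $\sum_l\|I_ly\|\le(M+2d)/M\le3$. Hence $|g(y)|\le3/m_h$ if $g\in K_h$ and $n_h\le M$. Fix a block sequence $\{y_r\}_r\subset V$ of such averages, with $M\to\infty$.

\textsc{Step 2}: Selection of $N$ averages.

For a cell $U$, let $\mu_y(t,U)$ be the supremum of $|s(y)|$ over the $t$-segments $s$ with end in $U$ (zero if there are none). This is non-increasing in $t$, and $\sum_{U\in\cP_\tau}\mu_y(t,U)\le\|y\|$ for $t\ge\tau$. After passing to a subsequence, the limits
$$\mu(U)=\lim_t\lim_r\mu_{y_r}(t,U)$$
exist for all cells, and $\mu$ satisfies the hypotheses of Lemma \ref{lm:cells}. Let $\cB$ be the set given by that lemma for $1/N$, and put $\varepsilon=1/(N|\cB|)$.

Choose $t_0\ge j$ so that $\cP_{t_0}$ separates $\cB$, the finite branches of $\cB$ are contained in $[0,t_0]$, and $\sum_{h>t_0}3/m_h\le\varepsilon$. Passing to a further subsequence, we may assume that for each infinite $b\in\cB$ those numbers $\psi_b(y_r)$ which lie in $[-1,1]$ differ from one another by at most $\varepsilon$.

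Now choose successively $t_1,x_1,t_2,\ldots,x_N,t_{N+1}$, where $t_0<t_1<\cdots$ and $x_1<\cdots<x_N$ are terms of $\{y_r\}_r$, so that:
\begin{enumerate}
\item[(a)] $\mu_{x_i}(t_i,U)\le\mu(U)+\varepsilon/(t_{i-1}+1)$ for all $U\in\cP_{t_{i-1}}$,
\item[(b)] $\|x_i\|_G\le\varepsilon$, and $|g(x_i)|\le3/m_h$ whenever $g\in K_h$ and $h\le t_i$,
\item[(c)] $\|x_i\|_{\ell_1}\sum_{h>t_{i+1}}1/m_h\le\varepsilon$,
\item[(d)] for $i<N$ and each infinite $b\in\cB$, $t_{i+2}$ is at least the number $t'$ given by Lemma \ref{lm:rigid} for $\lev x_i$ and $t_{i+1}$.
\end{enumerate}
At each stage it is enough to take the new number, or the index of the new vector, sufficiently large.

\textsc{Step 3}: Let $f=\sum_hg_h\in K\setminus G$ be as in \eqref{eq:dec}, and put $f^{(i)}=\sum_{t_i<h\le t_{i+1}}g_h$. Then for every interval $A\subset\{1,\ldots,N\}$,
\begin{equation}\label{eq:own}
\Big|\sum_{i\in A}(-1)^if^{(i)}(x_i)\Big|\le19.
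\end{equation}

If $f$ is a single $g_h$, there is at most one non-zero term. So let $f$ be an admissible sum of $\tau$-segments. For each of these segments $s$, the part $s^{(i)}$ is a restriction of $s$ to an interval, and it is a $t_i$-segment with the same end. In particular $f^{(i)}\in K$.

If $t_{i+1}\le\tau$ then $f^{(i)}=0$. At most two indices satisfy $t_{i-1}<\tau<t_{i+1}$, and they contribute at most $2$. For the other indices we have $\tau\le t_{i-1}$, so the ends of the segments lie in different cells of $\cP_{t_{i-1}}$. By (a), the segments whose cell misses $\cB$ contribute at most $1/N+\varepsilon$ for each $i$, hence at most $2$ altogether.

It remains to treat the cells which meet $\cB$. Each of them contains just one $b\in\cB$. Fix $b$. At most one segment $s$ of $f$ has its end in $U_\tau(b)$. The set $J$ of those $i\in A$ for which $\tau\le t_{i-1}$ and the end of $s$ lies in $U_{t_{i-1}}(b)$ is an interval. By (a), for $i\in J$ we have $|s^{(i)}(x_i)|\le w_b$, where $w_b=\mu(U_{t_0}(b))+\varepsilon$. We claim that
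\begin{equation}\label{eq:b}
\Big|\sum_{i\in J}(-1)^is^{(i)}(x_i)\Big|\le6w_b+3N\varepsilon.
\end{equation}
Since $\sum_bw_b\le2$, the right-hand sides add up to at most $15$, and \eqref{eq:own} will follow.

Discard the last three indices of $J$ (all of them, if there are fewer). For each remaining $i$, the end of $s$ lies in $U_{t_{i+2}}(b)$. If $b$ is finite, this forces $s^{(i)}=0$. Suppose that $b$ is infinite. Let $i_1$ and $i_2$ be the first and the last remaining index with $s^{(i)}(x_i)\ne0$, if there are any, and let $i_1<i<i_2$.

The segment $s$ is the restriction to an interval of the sum of a special sequence $\{(f_n,j_n)\}_n$, and its support meets those of $x_{i_1}$ and $x_{i_2}$. So $s$ equals that sum on $\ran x_i$. By (d), applied to $i_2$, we get $s(x_i)=\psi_b(x_i)$, and this number lies in $[-1,1]$. Next we compare $s(x_i)$ with $s^{(i)}(x_i)$. The terms $f_n$ with $j_n\le t_{i_1}$ precede a term which meets $x_{i_1}$, so they vanish at $x_i$. The terms with $t_{i_1}<j_n\le t_i$ contribute at most $\varepsilon$ by (b), and so do those with $j_n>t_{i+1}$ by (c). Hence $|s^{(i)}(x_i)-\psi_b(x_i)|\le2\varepsilon$.

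Consequently the numbers $s^{(i)}(x_i)$ with $i_1<i<i_2$ differ by at most $5\varepsilon$, and their alternating sum has modulus at most $w_b+3N\varepsilon$. Adding $i_1$, $i_2$ and the discarded indices, we obtain \eqref{eq:b}.

\textsc{Step 4}: Conclusion.

Put $x_A=\sum_{i\in A}(-1)^ix_i$ and $\nu(A)=\|x_A\|$. We verify \eqref{eq:rec}. By (b), $\|x_A\|_G\le1$. Let $f=\sum_hg_h\in K\setminus G$, and split $f(x_A)=\sum_{i,h}(-1)^ig_h(x_i)$ according to the size of $h$. The terms with $h>t_{i+1}$ contribute at most $1$ by (c). Those with $t_i<h\le t_{i+1}$ contribute at most $19$. Those with $j\le h\le t_i$ contribute at most $6|A|/m_j$ by (b).

For $h<j$ write $g_h=m_h^{-1}\sum_{l\le n_h}g_{h,l}$ with successive $g_{h,l}\in K$, and let $A_l=\{i\in A:\ran x_i\subset\ran g_{h,l}\}$. If $i\in A$ is in no $A_l$ and $g_h(x_i)\ne0$, then $\ran x_i$ contains an endpoint of some $\ran g_{h,l}$. There are at most $2n_h$ such indices, so by (b),
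$$|g_h(x_A)|\le\frac1{m_h}\Big(6n_h+\sum_l\nu(A_l)\Big).$$
Since $20+3n_{j-1}\le13n_{j-1}$, we obtain \eqref{eq:rec}.

By Lemma \ref{lm:count}, the vector $u'=(m_j/N)\sum_{i\le N}(-1)^ix_i$ has norm at most $26$. Choose $k_i\in K$ with $\ran k_i\subset\ran x_i$ and $k_i(x_i)\ge1/3$. Then $f=m_j^{-1}\sum_i(-1)^ik_i$ belongs to $K_j$ and $f(u')\ge1/3$. Take $u=u'/f(u')$.
\end{proof}

\begin{prop}\label{pr:star}
Let $G$ be singular, let $Z\subset Y$ be an infinite-dimensional closed subspace, and let $D\subset Y^*$ be countable. Then there are $b\in\Gamma(Y)$ and a bounded sequence $\{z_n\}_n\subset Z$ such that $\varphi_b(z_n)\to1$ and $g(z_n)\to0$ for all $g\in D$. Moreover, in the special sequence of $b$, the free entry of each $j_{n+1}$ may be prescribed as any function of $(f_1,j_1),\ldots,(f_n,j_n)$.
\end{prop}

\begin{proof}
Let $\lambda\le\omega_1$ be least such that $P_\lambda|_Z$ is not strictly singular. As the levels are finite, $\lambda$ is a limit ordinal. Shrinking $Z$, we may assume that $P_\lambda|_Z$ is an isomorphic embedding. Since $P_\alpha|_Z$ is strictly singular for $\alpha<\lambda$, a gliding hump argument gives vectors $w_r\in Z$ and a normalized block sequence $\{y_r\}_r$, with levels below $\lambda$, such that $\|P_\lambda w_r-y_r\|\le2^{-r}$. The linear map $R:\spn\{y_r\}_r\to Z$ given by $Ry_r=w_r$ satisfies
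$$\|P_\lambda Ry-y\|\le2^{-n}\|y\|\quad\text{for }y\in\spn\{y_r\}_{r>n},\ n\ge0.$$
In particular, $R$ is bounded.

Let $D=\{g_i\}_i$. We construct vectors $u_n$ and a special sequence by induction. Let $j_1$ be any immediate successor of $0$. For $n>1$, the pairs already chosen allow us to pick a node $j_n$ with a suitable label and the prescribed free entry. The common kernel of $g_1R,\ldots,g_nR$ in $\spn\{y_r\}_{r>n}$ contains a block subspace lying after $u_{n-1}$. Lemma \ref{lm:exact}, applied to this subspace and to $j_n$, gives $u_n$ and $f_n$.

Let $b$ be the resulting branch and $z_n=Ru_n$. Then $g_i(z_n)=0$ for $n\ge i$. As $\varphi_b(u_n)=1$ and $\varphi_b=\varphi_bP_\lambda$, we have $\varphi_b(z_n)\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Take $\Lambda=\omega_1$ (one point on each level), and let $G$ consist of the finitely supported rational elements of the unit ball of $\ell_2(\omega_1)$. This ground set is singular by Remark \ref{rem:neg}. We apply Theorem \ref{th:crit} to $E_0=Y_0$, the unit vectors $e_\alpha\in Y=Y_0^*$ and the family $\{\varphi_b\}_{b\in\Gamma(Y)}$.

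Fix $\alpha_1<\cdots<\alpha_{n_j}$ and signs $\epsilon_i$. The function $\nu(A)=\|\sum_{i\in A}\epsilon_ie_{\alpha_i}\|$ satisfies \eqref{eq:rec}. Indeed, an element of $G$ gives at most $\sqrt{|A|}\le m_j+|A|/m_j$, where $m_j\le2n_{j-1}$. In \eqref{eq:dec}, the terms with $h\ge j$ give at most $2|A|/m_j$, and those with $h<j$ are bounded by the last sum in \eqref{eq:rec}. Hence $\|n_j^{-1}\sum_i\epsilon_ie_{\alpha_i}\|\le26/m_j$. It follows that $\{x(e_\alpha)\}_\alpha\in c_0(\omega_1)$ for each $x\in Y^*$. In particular $\{e_\alpha\}_\alpha\cup\{0\}$ is weakly compact, and $Y$ is weakly compactly generated. The space $E_{0,\beta}=P_\beta^*(Y_0)$ is separable, so (i) holds.

Condition (ii) follows from \eqref{eq:c0}. For (iii), apply Proposition \ref{pr:star} to the set $D$ formed by the $\varphi_b$ with $b\in\Gamma_0$ and the countably many coordinate functionals which do not vanish on $Z$.
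\end{proof}

We close the section with some applications.

\begin{cor}
The existence of a J\'onsson space is independent of \textup{ZFC}.
\end{cor}

\begin{proof}
A J\'onsson space has density $\omega_1$, because its closed subspaces of that density have finite codimension. Every infinite-dimensional Banach space of density less than the bounding number $\mathfrak b$ has a separable quotient \cite{SS}. So there are no J\'onsson spaces if $\mathfrak b>\omega_1$.
\end{proof}

\begin{cor}
Every operator on a J\'onsson space $E$ has separable range or is Fredholm of index zero. Hence $E$ is isomorphic to none of its proper subspaces and to none of its proper quotients.
\end{cor}

\begin{proof}
The operators with separable range form a linear space $\mathcal S$ which does not contain the identity $I_E$. By Proposition \ref{pr:basic}, all other operators are semi-Fredholm, so the index (possibly infinite) is locally constant outside $\mathcal S$ \cite[Theorem IV.5.17]{K}. Let $T\notin\mathcal S$. If both line segments joining $T$ to $I_E$ and to $-I_E$ met $\mathcal S$, we would have $I_E\in\mathcal S$. Hence $T$ has index zero.
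\end{proof}

Non-separable spaces without uncountable biorthogonal systems were constructed by Kunen (see \cite{N}) and Shelah \cite{Sh85}. Kunen's space has no equivalent Fr\'echet differentiable norm \cite{JM}. In contrast, we have the following.

\begin{cor}
Under \textup{CH}, there is a non-separable Banach space with a Fr\'echet differentiable norm and no uncountable biorthogonal system.
\end{cor}

\begin{proof}
A space with weakly compactly generated dual has an equivalent Fr\'echet differentiable norm \cite{F}. Removing a countably infinite set from an uncountable biorthogonal system leaves vectors whose closed span is non-separable and infinite-codimensional. So the space of Theorem \ref{th:main} contains no such system.
\end{proof}

\section{J\'onsson subspaces of $\ell_\infty$}

In this section we prove the following refinement of Theorem \ref{th:main}. Together with Proposition \ref{pr:basic}, it yields Theorem \ref{th:intro}.

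\begin{thm}\label{th:linf}
Under \textup{CH}, $\ell_\infty$ contains a J\'onsson space with weakly compactly generated dual.
\end{thm}

Throughout the proof, $Y$ and $Y_0$ are the spaces on $\omega_1$ used for Theorem \ref{th:main}, and segments and special sequences are those of $Y$. We shall build a separable space $F=Y(\Lambda,G)$ whose levels record the finite-dimensional pieces of $Y$. Then Theorem \ref{th:crit} will be applied to a predual of $F\oplus Y$ which is normed by $F$ alone.

\begin{proof}
\textsc{Step 1}: A countable tree of types.

For $k\ge1$ consider the following finite list of sets of functions $\omega_1\to[-1,1]$: the ball $B_{Y^*}$ and, for each $0\le\tau<j\le k$, the set of $\tau$-segments with end $j$. All these sets are stable under restriction to intervals. Given $\gamma<\omega_1$, restrict their elements to $C_k(\gamma)$, write the values in the increasing order of the coordinates, and round them down to multiples of $k^{-2}$. This produces a list $r_k(\gamma)$ of finite sets of tuples. For fixed $k$ there are only finitely many possible lists. Define $\sigma_0(\alpha)=\emptyset$, and let $\sigma_k(\alpha)$ be the finite sequence
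$$\sigma_k(\alpha)=\big((k,\sigma_{k-1}(\gamma),r_k(\gamma))\big)_{\gamma\in C_k(\alpha)},$$
written in the increasing order of $\gamma$ and indexed by $1,\ldots,\pi_k(\alpha)$.

The set $\Lambda_k=\{\sigma_k(\alpha):\alpha<\omega_1\}$ is finite. We take it as level $k$ of $\Lambda=\bigcup_{k\ge1}\Lambda_k$. Since $\sigma_{k+1}(\alpha)$ determines $\sigma_k(\alpha)$, the set $\Lambda$ is a tree (with finitely many roots) in which $\sigma_k(\alpha)$ is the immediate predecessor of $\sigma_{k+1}(\alpha)$. For $h\in c_{00}(\omega_1)$ put
$$\sigma_kh=\sum_\alpha h(\alpha)\mathbf 1_{\{\sigma_k(\alpha)\}},\qquad L_kh=\sum_{l\ge k}\sigma_lh.$$

If $\gamma$ is the $i$-th element of $C_k(\alpha)$, then $\sigma_k(\gamma)$ is the initial part of $\sigma_k(\alpha)$ of length $i$. In particular, $\sigma_k$ is injective on $k$-small sets. Now let $S$ be a set of the $k$-th list, and let $h\in S$ and $y\in Y$ each have $k$-small support. We claim that
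\begin{equation}\label{eq:type}
|\langle\sigma_kh,\sigma_ky\rangle-h'(y)|\le\|y\|/k\quad\text{for some }h'\in S.
\end{equation}
Indeed, let $\supp h\subset C_k(\beta)=\{\gamma_1<\gamma_2<\cdots\}$ and $\supp y\subset C_k(\beta')=\{\gamma'_1<\gamma'_2<\cdots\}$. Let $d\le k$ be the length of the longest common initial part of $\sigma_k(\beta)$ and $\sigma_k(\beta')$. Then $\langle\sigma_kh,\sigma_ky\rangle=\sum_{i\le d}h(\gamma_i)y(\gamma_i')$. If $d=0$, take $h'=0$. Otherwise $r_k(\gamma_d)=r_k(\gamma'_d)$, so some $h'\in S$ satisfies $|h'(\gamma_i')-h(\gamma_i)|\le k^{-2}$ for $i\le d$. Its restriction to $[0,\gamma_d']$ satisfies \eqref{eq:type}.

\textsc{Step 2}: The space $F$.

Let $b\in\Gamma(Y)$ have special sequence $\{(f_n,j_n)\}_n$. Let $k_n$ be the least $k\ge j_n$ for which $\supp(f_1+\cdots+f_n)$ is $k$-small. The sequence $\{k_n\}_n$ is non-decreasing and $k_n\ge n$. Define functions on $\Lambda$ by
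$$\xi_b^\tau=\sum_{j_n>\tau}L_{k_n}f_n,\qquad\xi_b=\xi_b^0.$$
Then $\xi_b^\tau$ vanishes on the levels $\le\tau$. The restriction of $\xi_b$ to the levels $\le n$ depends only on the first $n$ pairs of the special sequence. Fix a numbering of the finitely supported rational functions on $\Lambda$. We call $b$ \textbf{faithful} if, for every $n\ge1$, the free entry of $j_{n+1}$ is the number of that restriction. By its last assertion, Proposition \ref{pr:star} can be made to produce a faithful branch.

Let $G=G_1\cup G_2\cup G_3$, where $G_i$ consists of the restrictions to finite intervals of levels of the functions in item $(i)$ below.
\begin{enumerate}
\item[(1)] $\sum_ra_r\mathbf 1_{S_r}$, where the $S_r$ are finitely many disjoint order intervals of the tree $\Lambda$, $a_r\in\Q$ and $\sum_ra_r^2\le1$.
\item[(2)] $L_kh$, where $h\in B_{Y^*}$ is a finitely supported rational functional with $k$-small support.
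\item[(3)] $\sum_r\pm\xi_{b_r}^\tau$, where the $b_r$ are faithful branches in different cells of $\cP_\tau$.
\end{enumerate}
This is a ground set: the values in (3) are bounded by $\sum_h1/m_h$, as no node is used twice. Let $F=Y(\Lambda,G)$, with predual $F_0$ as in Lemma \ref{lm:dual}. The space $F$ is separable, and all the functions in (1)--(3) belong to $B_{F^*}$. We claim that
\begin{equation}\label{eq:test}
\|\sigma_ky\|_F\le2\|y\|\quad\text{if $y\in Y$ has $k$-small support.}
\end{equation}
The vector $z=\sigma_ky$ lives on one level. So by \eqref{eq:dec}, the norming functionals of $F$ outside $G$ give at most $\|z\|/2$, and therefore $\|z\|=\|z\|_G$. Elements of $G_1$ give at most $\|y\|_{\ell_2}\le\|y\|$. Elements of $G_2$ give at most $2\|y\|$ by \eqref{eq:type}. On level $k$, a non-zero element of $G_3$ has the form $\sum_r\pm\sigma_ks_r$. Here the $s_r$ are at most $\tau+1\le k$ non-zero $\tau$-segments with $k$-small supports, whose ends are at most $k$ and lie in different cells of $\cP_\tau$. By \eqref{eq:type}, its value at $z$ is within $\|y\|$ of the value at $y$ of an admissible sum. This proves \eqref{eq:test}.

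\textsc{Step 3}: The ground set $G$ is singular.

Put $q_i(x)=\sup_{g\in G_i}g(x)$ for $i=1,2,3$. Let $q_0(x)$ be the supremum of $|(I\xi_b)(x)|$ over all faithful $b$ and all intervals $I$, so that $q_0\le q_3$. Since at most $\tau$ indices $n$ satisfy $j_n\le\tau$,
\begin{equation}\label{eq:head}
|(I\xi_b-I\xi_b^\tau)(x)|\le\tau q_2(x).
\end{equation}
Starting from any block subspace of $F$, we pass to smaller ones on which $q_1$, $q_2$, $q_0$ and $q_3$ become negligible, in this order.

\emph{The seminorm $q_1$.} This is the James tree norm on $\Lambda$. An order embedding of $\Lambda$ into the dyadic tree gives an operator $J$ from $F$ into the James tree space with $\|Jx\|=q_1(x)$. Every infinite-dimensional closed subspace of that space contains $\ell_2$ \cite{Ja}. However, $F$ does not contain $\ell_2$: otherwise some block sequence would be equivalent to the basis of $\ell_2$, contrary to \eqref{eq:low}. So $J$ is strictly singular, and the first sentence of Remark \ref{rem:neg} applies.

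\emph{The seminorm $q_2$.} Each $g\in G_2$ has the following property, with $q=q_1$:
\begin{equation}\label{eq:late}
\text{for some $k$, $g$ vanishes on the levels below $k$ and }|g(x)|\le(k+1)^2q(x)\text{ for all }x.
\end{equation}
From a normalized block sequence on which $q$ tends to zero, choose $x_1<\cdots<x_N$ with $(1+\max\lev x_{i-1})^2q(x_i)\le1/N$ for $i>1$. Given $g$, let $i_0$ be the first index with $\max\lev x_{i_0}\ge k$. Then $g(x_i)=0$ for $i<i_0$, and $|g(x_i)|\le1/N$ for $i>i_0$. Hence $q_2(\sum_i(-1)^ix_i)\le2$, and Remark \ref{rem:neg} applies.

\emph{The seminorm $q_0$.} Let $\{y_r\}_r$ be a normalized block sequence with $q_2(y_r)\to0$, and fix $N$. For a cell $U$, let $\mu_y(U)$ be the supremum of $|\xi_a(y)|$ over the faithful branches $a\in U$ (zero if there are none). By \eqref{eq:head} and the definition of $G_3$,
$$\sum_{U\in\cP_\tau}\mu_y(U)\le\|y\|+\tau(\tau+1)q_2(y).$$
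So, after passing to a subsequence, $\mu(U)=\lim_r\mu_{y_r}(U)$ exists and satisfies the hypotheses of Lemma \ref{lm:cells}. Let $\cB$ be given by that lemma for $1/N$. Choose $t_1$ so that $\cP_{t_1}$ separates $\cB$ and the finite branches of $\cB$ are contained in $[0,t_1]$.

Fix $b\in\cB$ and $r$, and consider the faithful branches $a\in U_t(b)$ for large $t$. If $b$ is infinite, faithfulness shows that $\xi_a(y_r)$ has the same value for all of them. If $b$ is finite, then $\xi_a^{t_1}=\xi_a^t$ vanishes at $y_r$, so $|\xi_a(y_r)|\le t_1q_2(y_r)$. Passing to a further subsequence, we obtain numbers $d_b\in[-1,1]$ such that for each $r$ there is $t$ with
\begin{equation}\label{eq:db}
|\xi_a(y_r)-d_b|\le1/N\quad\text{for all $b\in\cB$ and all faithful }a\in U_t(b).
\end{equation}
Now choose successively terms $x_i$ of $\{y_r\}_r$ and numbers $t_{i+1}>t_i$, as follows. Take $x_i>x_{i-1}$ with $\mu_{x_i}(U)\le2/N$ for all $U\in\cP_{t_i}$ missing $\cB$. Then take $t_{i+1}$ so that \eqref{eq:db} holds for $x_i$ with $t=t_{i+1}$.

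Let $a$ be faithful. The indices $i\le N$ for which $U_{t_i}(a)$ meets $\cB$ form an initial interval $[1,i_0]$, possibly empty, and all these cells contain the same $b\in\cB$. Thus $|\xi_a(x_i)-d_b|\le1/N$ for $i<i_0$, and $|\xi_a(x_i)|\le2/N$ for $i>i_0$. It follows that $|\sum_{i\in A}(-1)^i\xi_a(x_i)|\le4$ for every interval $A$. An interval of levels cuts at most two of the $x_i$, so $q_0(\sum_i(-1)^ix_i)\le6$. Remark \ref{rem:neg} applies again.

\emph{The seminorm $q_3$.} By \eqref{eq:head}, each $g\in G_3$ satisfies \eqref{eq:late} with $k=\tau$ and $q=q_0+q_2$. The argument used for $q_2$ completes this step.

\textsc{Step 4}: A predual of $F\oplus Y$.

For $h\in c_{00}(\omega_1)$ put $Lh=L_1h+F_0\in F^*/F_0$. The definition of $G_2$ gives $\|Lh\|\le\|h\|_{Y^*}$. Conversely, let $\xi\in L_1h+F_0$ and $y\in c_{00}(\omega_1)$. For large $k$ we have $\langle\sigma_kh,\sigma_ky\rangle=h(y)$, and $\sigma_ky\to0$ weak$^*$ in $F$ by \eqref{eq:test}. Hence $\xi(\sigma_ky)\to h(y)$, and so $|h(y)|\le2\|\xi\|\|y\|$. Thus $L$ extends to an operator $Y_0\to F^*/F_0$ with $\|Lh\|\ge\|h\|/2$. Define
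$$E_0=\{(\xi,h)\in F^*\oplus Y_0:\ \xi+F_0=Lh\}.$$
This is a closed subspace of $F^*\oplus Y^*$, and
\begin{equation}\label{eq:emb}
\|h\|\le2\|\xi\|\quad\text{for all }(\xi,h)\in E_0.
\end{equation}
The second projection maps $E_0$ onto $Y_0$, with kernel $F_0\oplus\{0\}$. So $E_0$ is non-separable, and it is the closed span of $F_0\oplus\{0\}$ and the vectors $(L_1e_\alpha^*,e_\alpha^*)$.

The canonical map $F\oplus Y\to E_0^*$ is an onto isomorphism. Indeed, a functional on $E_0$ agrees on $F_0\oplus\{0\}$ with a unique element of $F$, and the difference is given by a unique element of $Y_0^*=Y$. We therefore identify $E_0^{**}$ with $F^*\oplus Y^*$.

\textsc{Step 5}: Conclusion.

We check the hypotheses of Theorem \ref{th:crit} for the vectors $(0,e_\alpha)\in F\oplus Y$ and the family
$$\{(\xi_b,\varphi_b):b\in\Gamma(Y)\text{ faithful}\}\cup\{(\chi_c,0):c\in\Gamma(F)\},$$
where $\chi_c$ is the sum of the infinite special sequence of $F$ with branch $c$.

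Condition (i) follows from the corresponding facts for $Y_0$ and the separability of $F_0$. The pair $(\xi_b-\xi_b^\tau,\varphi_b-\varphi_b^\tau)$ belongs to $E_0$. So (ii) follows from the definition of $G_3$ and from \eqref{eq:c0}, applied in $Y$ and in $F$.

Let $Z$ and $\Gamma_0$ be as in (iii), and let $P^F$ and $P^Y$ be the projections of $F\oplus Y$. Let $D$ consist of the functionals indexed by $\Gamma_0$ and the countably many coordinate functionals of $F$ and $Y$ which do not vanish on $Z$. By Kato's theorem we may shrink $Z$ so that $JP^F|_Z$ is compact. Then a bounded sequence $\{z_n\}_n\subset Z$ which tends to zero on $D$ is weak$^*$-null. Indeed, compactness gives $q_1(P^Fz_n)\to0$, so $(L_1e_\alpha^*)(P^Fz_n)\to0$ for all $\alpha$.

Shrinking $Z$ once more, we may assume that one of the following cases occurs.
\begin{itemize}
\item $P^F|_Z$ is an isomorphic embedding. Transfer $D$ to $P^F(Z)$, extend these functionals to $F$, and apply Proposition \ref{pr:star} in $F$. We get a bounded sequence $\{z_n\}_n\subset Z$ tending to zero on $D$, and $c\in\Gamma(F)$ with $(\chi_c,0)(z_n)\to1$.
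\item $P^F|_Z$ is compact and $P^Y|_Z$ is an isomorphic embedding. In the same way, Proposition \ref{pr:star} in $Y$ gives a bounded sequence $\{z_n\}_n\subset Z$ tending to zero on $D$, and a faithful $b$ with $\varphi_b(P^Yz_n)\to1$. By compactness $\|P^Fz_n\|\to0$, so $(\xi_b,\varphi_b)(z_n)\to1$.
\end{itemize}
Thus (iii) holds.

Let $E\subset F^*\oplus Y^*$ be the J\'onsson space given by Theorem \ref{th:crit}. Its dual is isomorphic to $F\oplus Y$, which is weakly compactly generated. By \eqref{eq:emb}, the projection onto $F^*$ is bounded below on $E_0$. Hence it is bounded below on $E$ if $\delta$ is small enough. As $F$ is separable, $F^*$ embeds into $\ell_\infty$, and so does $E$.
\end{proof}

\begin{rem}\label{rem:O}\normalfont
It is observed in \cite{A} that Question 2 there would be settled by a quotient of the space of \cite{O} which embeds into $\ell_\infty$. No such quotient of infinite dimension exists. As described in \cite[Section 2]{A}, that space has the form $X=\ker(Q-B)\subset X_0^{**}$. Here $X^*$ is identified with $H=X_0^*$, which has a transfinite basis of length $\omega_1$ whose coordinate functionals span $X_0$. Moreover, $H$ has no infinite-dimensional reflexive subspace, and $B^*$ takes its values in $H$, so it is weakly compact.

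Suppose that $X/M$ embeds into $\ell_\infty$. Then $B_{M^\perp}$ lies in the weak$^*$ closure of a countable bounded subset of $P_\lambda(H)$, for some $\lambda<\omega_1$. Taking cluster points in $H^{**}=H\oplus X_0^\perp$, we see that each point of this closure has the form $y+B^*v$, with $y\in P_\lambda(H)$ and $v$ in a fixed bounded set. So $I_H-P_\lambda$ is weakly compact on $M^\perp$. It is bounded below on $S^\perp$, where $S\subset X$ is any separable subspace which norms $P_\lambda(H)$. Hence $(M+S)^\perp$ is reflexive, and thus finite-dimensional. Therefore $X/M$ is separable, and so it is finite-dimensional.
\end{rem}

Theorems \ref{th:O} and \ref{th:intro}, together with the results of Murray, Mackey and Rosenthal quoted in the Introduction, give the next corollary.

\begin{cor}
Relative to the consistency of a measurable cardinal, each of the following statements is independent of \textup{ZFC}.
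\begin{enumerate}
\item[(1)] Every infinite-dimensional closed subspace of $\ell_\infty$ has a separable quotient.
\item[(2)] Every infinite-dimensional Banach space has a quasicomplemented closed subspace of infinite dimension and codimension.
\end{enumerate}
\end{cor}

Finally, we show that the extensions of the theorems of Johnson and Plichko obtained in \cite[Section 3]{JLR} fail without separable quotients, even for subspaces of $\ell_\infty$.

\begin{cor}\label{cr:JP}
Let $E\subset\ell_\infty$ be a J\'onsson space. There are a Banach space $H$ and an injective operator $T:E\to H$ with proper dense range such that:
\begin{enumerate}
\item[(a)] $T^*(H^*)\cap Z\ne\{0\}$ for every infinite-dimensional weak$^*$-closed subspace $Z\subset E^*$.
\item[(b)] In $E\oplus H$, the subspace $E\oplus\{0\}$ is a quasicomplement but not a complement of the graph of $T$, and none of its closed infinite-codimensional subspaces is a quasicomplement of that graph.
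\end{enumerate}
\end{cor}

\begin{proof}
Take a separable infinite-dimensional closed subspace $M\subset E$ and an injective compact operator $A:E\to\ell_2$. Put $Tx=(x+M,Ax)\in(E/M)\oplus\ell_2$ and $H=\overline{T(E)}$. The operator $T$ is injective and compact on $M$, so its range is not closed. The space $H$ is non-separable. Hence $T(X)$ is not dense in $H$ for any closed infinite-codimensional subspace $X\subset E$. Assertion (a) follows by applying the Hahn--Banach theorem with $X^\perp=Z$. Assertion (b) follows because the graph of $T$ is the kernel of the surjection $(x,h)\mapsto Tx-h$ onto $H$.
\end{proof}

\end{document}
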